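\documentclass[11pt]{article}
\usepackage[a4paper,margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathcal C}
\newcommand{\U}{\mathcal U}
\newcommand{\dd}{\,\mathrm d}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\spt}{spt}
\DeclareMathOperator{\reg}{reg}
\title{Uniqueness of conical tangent flows in mean curvature flow\\ without stability}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We prove uniqueness of multiplicity-one tangent flows modeled on minimal cones with smooth link, for integral Brakke flows in any codimension, with no stability assumption. For a nonresonant cone, the only obstruction is a rapidly decaying stationary varifold that forms within a logarithmic factor of the parabolic scale. The main tool is a one-sided Lojasiewicz inequality. We deduce uniqueness, with no further condition on the cone, for zero-Maslov Lagrangian flows. We also deduce it for smooth flows at every quadratic cone $\C_{p,q}$, $p,q\ge1$, and for smooth oriented flows at unions of linearly independent planes.
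\end{abstract}

\tableofcontents

\section{Introduction}
\subsection{Main theorem}
By Huisken's monotonicity formula \cite{Huisken}, the parabolic dilations of a mean curvature flow about a spacetime point subconverge to a self-shrinking flow, called a tangent flow. The uniqueness problem asks whether different subsequences can have different limits. Following the method of Simon \cite{Simon}, uniqueness was proved for compact shrinkers by Schulze \cite{Schulze}, for round cylinders by Colding--Minicozzi \cite{CM}, and for asymptotically conical shrinkers by Chodosh--Schulze \cite{CS}.

Less is known when the tangent flow is a minimal cone, because the flow need not be graphical near the vertex. Stolarski \cite{Stolarski} proves uniqueness when the link is smooth and the mean curvature is locally bounded. For Lagrangian flows, Lotay--Schulze--Sz\'ekelyhidi \cite{LSS} treat two transverse planes in dimension two. Li--Sz\'ekelyhidi \cite{LS} treat exact flows with bounded angle and integrable special Lagrangian cones, provided that the link is connected or the dimension is two.

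The closest result to ours is that of Fang--Han \cite{FH}. They prove uniqueness for smooth hypersurface flows when the cone is strictly stable (S1), is nonresonant (S2), and satisfies a Liouville property for stationary varifolds (S3). This covers the quadratic cones
\[
\C_{p,q}=\{(x,y)\in\R^{p+1}\oplus\R^{q+1}:q|x|^2=p|y|^2\}
\]
with $p+q\ge6$. Their sequel \cite{FH2}, on cylinders over cones, also assumes strict stability. Here we remove (S1), weaken (S3), and allow weak flows, any codimension, and disconnected links.

\paragraph{Main result.}
Let $m\ge2$, let $\Sigma^{m-1}\subset S^{n-1}$ be a smooth closed embedded minimal submanifold, and let $\C\subset\R^n$ be the multiplicity-one cone over it. Throughout, $(M_t)_{t_0\le t<T}$ is an integral Brakke flow with
\begin{equation}\label{area}
\mu_{M_t}(B_R(x))\le\Lambda R^m\qquad\text{for all }t,x,R,
\end{equation}
and \emph{one tangent flow at $(x_0,T)$ is the static cone $\C$}. Tangent flows are considered at negative times. With $r=|X|$ and $c_m=(4\pi)^{-m/2}$, put
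\[
N_s=e^{s/2}(M_{T-e^{-s}}-x_0),\qquad \rho=c_me^{-r^2/4},\qquad \Phi=\mathbf H+\tfrac12X^\perp,
\]
\[
F(N)=\int_N\rho\dd\mu,\qquad G(N)^2=\int_N|\Phi|^2\rho\dd\mu,\qquad
J(N)=\int_N\frac{|X^\perp|^2}{(1+r^2)^2}\rho\dd\mu .
\]
Then $E(s)=F(N_s)-F(\C)$ decreases to zero. Under \eqref{area}, weak convergence of measures is metrized by
\[
\mathbf d(N,N')=\sup\Big\{\Big|\int_N\varphi\rho\dd\mu-\int_{N'}\varphi\rho\dd\mu\Big|:\varphi\in C^1_c(\R^n),\ \|\varphi\|_{C^1}\le1\Big\}.
\]
The conclusion we seek is
\begin{equation}\tag{U}
\text{every tangent flow at $(x_0,T)$ is $\C$, and }\mathbf d(N_s,\C)=O(s^{-\alpha})\text{ for some }\alpha>0 .
\end{equation}

Let $L_\Sigma$ be the Jacobi operator on the normal bundle $N\Sigma$ of $\Sigma$ in the sphere. Let $K=\ker L_\Sigma$, and let $P_K$ be the $L^2$ projection onto $K$. We call $\Sigma$ \emph{integrable} if the nearby minimal submanifolds form a manifold of dimension $\dim K$. Write $\tau=\log r$, and use a dot for $\partial_\tau$. The \emph{graph} of a $\tau$-dependent section $w$ of $N\Sigma$ is
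\[
\{e^\tau\mathcal P(w(\tau,\omega))\},\qquad \mathcal P(w)=(\omega+w)/\sqrt{1+|w|^2},
\]
with multiplicity one. Derivatives $D^jw$ are taken on the cylinder $\R\times\Sigma$.
\begin{itemize}
\item \textbf{Nonresonance.} This is the condition
\begin{equation}\tag{N}
(1-2k)(m-1-2k)\notin\operatorname{Spec}(-L_\Sigma+m-1)\qquad(k\in\mathbb Z,\ 1\le k\le m/4).
\end{equation}
It is empty for $m=2,3$.
\item \textbf{Fast bubbles.} A \emph{fast bubble} is a stationary integral $m$-varifold $V\ne\C$ in $\R^n$ which, outside a ball, is the graph of $w$ with
\[
|w|+|Dw|+|D^2w|=O(r^{-\varsigma})\qquad\text{for some }\varsigma>m/2.
\]
Its \emph{flux} is $\mathfrak f(V)=\lim_{\tau\to\infty}r^mP_K\dot w\in K$. The limit exists by Corollary~\ref{balance}.
\end{itemize}

\begin{thm}[Uniqueness of tangent flows]\label{main}
Suppose that $\C$ satisfies \textup{(N)}. If \textup{(U)} fails, then there are $s_i\to\infty$ and $r_i\to0$, with $r_i\ge s_i^{-1/m}$, such that $r_i^{-1}N_{s_i}$ converges as varifolds to a fast bubble $V$. If $\Sigma$ is integrable, then $\mathfrak f(V)=0$. In particular, \textup{(U)} holds whenever
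\begin{equation}\tag{B}
\text{$\C$ has no fast bubble, or $\Sigma$ is integrable and no fast bubble has zero flux.}
\end{equation}
\end{thm}

This contains \cite[Theorem~1.1]{FH}. Condition (S2) there is (N) for $k<m/4$. The value at $k=m/4$ is $-(m-2)^2/4$, and (S1) says that the whole spectrum lies above it. Finally, a fast bubble satisfies $\int\dist(X,\C)^2(1+r^2)^{-1}\dd\mu<\infty$, which (S3) forbids.

In the following situations neither (N) nor (B) has to be assumed.

\begin{thm}\label{uncond}
The conclusion \textup{(U)} holds in each of the following cases.
\begin{enumerate}
\item[(a)] $M_t$ is a smooth properly immersed zero-Maslov Lagrangian flow in $\mathbb C^m$.
\item[(b)] $M_t$ is a smooth properly embedded hypersurface flow, and $\C=\C_{p,q}$ with $p,q\ge1$.
\item[(c)] $M_t$ is smooth, properly immersed and oriented, and $\C$ is a union of linearly independent $m$-planes, for instance any two $m$-planes meeting only at the origin.
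\item[(d)] For every $R$ we have $\int_{N_s\cap B_R}|\mathbf H|^2\dd\mu\le C_Rs^{-1-2/m}$ for almost every large $s$. This holds if $|\mathbf H_{M_t}|\le C(T-t)^{-1/2}|\log(T-t)|^{-1/2-1/m}$ near $(x_0,T)$.
\end{enumerate}
\end{thm}

Part (a) removes exactness, the angle bound, integrability and connectedness from the uniqueness statements of \cite{LS}. Part (b) adds all the unstable quadratic cones to the range $p+q\ge6$ of \cite{FH}. Part (c) needs no Lagrangian condition. Part (d) replaces bounded mean curvature in \cite{Stolarski} by the Type~I rate, up to a logarithm.

\begin{thm}[Discrete Lojasiewicz inequality]\label{loja}
Assume \textup{(N)} and \textup{(B)}, or one of \textup{(a)--(c)} above. There are $0<\theta<1/2$ and $C<\infty$ such that, for large $s$,
\[
E(s)^{2(1-\theta)}\le C\big(E(s)-E(s+2)\big),\qquad
\int_s^\infty G(N_{s'})\dd s'\le CE(s)^\theta,\qquad E(s)\le Cs^{-1/(1-2\theta)}.
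\]
\end{thm}

\begin{cor}\label{gap}
Assume \textup{(N)} and \textup{(B)}. There is $c=c(\C,\Lambda)>0$ such that every integral varifold $S$ with $\Phi=0$, area ratios at most $\Lambda$, and $\mathbf d(S,\C)<c$ satisfies $F(S)\le F(\C)-cJ(S)$. Thus a nearby shrinker that is not a cone has strictly smaller Gaussian area than $\C$.
\end{cor}

One would like (U) for every flow and every minimal cone with smooth link. We do not prove this. The cases left open are resonant cones and flows that form a fast bubble as in Theorem~\ref{main}.

\subsection{Strategy and organization}
\paragraph{(A) A one-sided inequality.}
Since $E\ge0$, an upper bound for $F-F(\C)$ is enough. On an unstable cone the linearized shrinker equation has extra solutions, which oscillate at the vertex and cannot be bounded by $G$. We show that every such solution strictly \emph{lowers} the Gaussian area (Lemma~\ref{sign}).

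\paragraph{(B) Balancing the link.}
This gain is only quadratic. To use it for a nonintegrable link, we need a superlinear bound on the gradient of the reduced link area. We obtain one by testing the first variation with vector fields whose tangential divergence is stationary with respect to the plane (Lemma~\ref{fields}). The same fields detect the flux of a bubble.

\paragraph{(C) The vertex.}
As in \cite{LS,FH}, we either control a time slice near the vertex or blow up at an inner radius. The Hardy inequality of \cite{FH} is replaced by a weighted estimate for $\dot w$ at a nonindicial weight, which requires no positivity. The idea of working with $\dot w$ goes back to \cite{Simon}.

\paragraph{Organization.}
Section~\ref{prelim} contains the first-variation and linear estimates. Section~\ref{compact} proves the main compactness statement, Proposition~\ref{tri}. Section~\ref{proofs} deduces the general results and Theorem~\ref{uncond}(d). Section~\ref{examples} treats cases (a)--(c).

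\section{Preliminary estimates}\label{prelim}
In the static estimates, $N$ is an integral varifold satisfying \eqref{area} and $G(N)<\infty$. Inside an integral, $P$ is its tangent plane. Planes are identified with orthogonal projections. Constants in this section depend only on $\C$ and $\Lambda$.

\subsection{Gaussian first-variation estimates}
If $Z$ is $C^1$ away from the origin, with $|Z|\le Cr$ and $|DZ|\le C$, then
\begin{equation}\label{fv}
\int_N\big(\Div_PZ-\tfrac12X\cdot Z\big)\rho\dd\mu=-\int_N\Phi\cdot Z\,\rho\dd\mu .
\end{equation}
Cutoffs at zero and infinity are removed using \eqref{area}.

\begin{lem}\label{transport}
Let $N_s$ be a rescaled integral Brakke flow, $s_1<s_2$, and $\delta^2=F(N_{s_1})-F(N_{s_2})$. Then $\int_{s_1}^{s_2}G(N_s)^2\dd s\le\delta^2$. For $\varphi\in C^1_c$ with $|\varphi|\le1$,
\[
\Big|\int_{N_{s_2}}\varphi\rho\dd\mu-\int_{N_{s_1}}\varphi\rho\dd\mu\Big|
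\le\delta^2+\delta\Big(\int_{s_1}^{s_2}\!\!\int_{N_s}|D\varphi|^2\rho\dd\mu\dd s\Big)^{1/2}.
\]
In particular $\mathbf d(N_{s_1},N_{s_2})\le C\delta$ if $s_2-s_1\le2$.
\end{lem}
\begin{proof}
For $\psi\ge0$, Brakke's inequality bounds the increment of $\int\psi\rho\dd\mu$ from above by $\iint(D\psi\cdot\Phi-\psi|\Phi|^2)\rho\dd\mu\dd s$. Take $\psi=1$ and $\psi=1\pm\varphi$, and apply Cauchy--Schwarz.
\end{proof}

We use Brakke's regularity theorem \cite{Brakke,KT,Tonegawa} in the following form.
\begin{itemize}
\item[(R)] Suppose that integral Brakke flows converge as measures at each time, on an open spacetime set, to a smooth embedded multiplicity-one flow. Then on compact subsets they are eventually smooth, have multiplicity one, and converge smoothly.
\end{itemize}

\subsection{Reduction of the link and Gaussian Jacobi fields}
For a small section $u$ of $N\Sigma$, let $\mathcal A(u)=\int_\Sigma\mathcal L_0(\omega,u,\nabla u)$ be the area of $\mathcal P(u)$. Let $\mathcal G$ be the $L^2(\Sigma)$ gradient of $\mathcal A$, so $D\mathcal G(0)=-L_\Sigma$. The Lyapunov--Schmidt reduction of \cite{Simon} gives an analytic map $k$, from a neighborhood of $0\in K$ to smooth sections, with
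\[
k(0)=0,\qquad Dk(0)=\mathrm{Id},\qquad P_Kk(a)=a,\qquad q(a):=\mathcal G(k(a))\in K .
\]
For $f(a)=\mathcal A(k(a))$ we have $q=\nabla f$, $q(0)=0$ and $Dq(0)=0$. By the Lojasiewicz inequality, there is $\gamma\in(1,2]$ with
\begin{equation}\label{finite}
|f(a)-f(0)|\le C|q(a)|^\gamma .
\end{equation}
If $\Sigma$ is integrable, then $q\equiv0$. Let $\Sigma_a=\mathcal P(k(a))$, and let $\C_a$ be the cone over it. Put
\[
\varpi=r^me^{-r^2/4},\qquad A_m=\int_\R\varpi\dd\tau,\qquad\text{so that}\quad F(\C_a)=c_mA_mf(a).
\]

Let $(\lambda_j,\psi_j)$ be an orthonormal eigensystem of $-L_\Sigma+m-1$, and set $\nu_j^2=(m-2)^2/4+\lambda_j$. Thus $L_\Sigma\psi_j=(m^2/4-\nu_j^2)\psi_j$. We take $\nu_j>0$ when $\nu_j^2>0$. Only finitely many $\nu_j^2$ are nonpositive. Fix $\sigma$ such that
\begin{equation}\label{sigma}
\frac m2<\sigma<\min\Big\{\frac m2+1,\ \frac{\gamma m}2,\ \frac m2+\min_{\nu_j^2>0}\nu_j\Big\}.
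\end{equation}
In particular $\sigma<m$.

On the graph of a small $w$, let $\Pi\dot w$ be the component of $D\mathcal P(w)\dot w$ normal to the spherical slice. The map $\Pi$ depends smoothly on $(\omega,w,\nabla w)$ and is the identity when $w=\nabla w=0$. Then
\begin{equation}\label{graph}
\dd\mu=r^m\mathcal L_0\sqrt{1+|\Pi\dot w|^2}\dd\omega\dd\tau,\qquad
|X^\perp|^2=\frac{r^2|\Pi\dot w|^2}{1+|\Pi\dot w|^2}.
\end{equation}
The Euler--Lagrange expression of $F$ is therefore
\begin{equation}\label{EL}
\phi=\ddot w+(m-r^2/2)\dot w-\mathcal G(w)+\mathcal R .
\end{equation}
Here $\phi$ is the image of $r\Phi$ under an isomorphism depending smoothly on $(\omega,w,Dw)$. The remainder $\mathcal R$ is linear in $(\dot w,D\dot w)$. Its coefficients are smooth functions of $r^2$, $\omega$ and the 2-jet of $w$, and they vanish with that jet. Differentiating in $\tau$, we find for $z=\dot w$ that
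\begin{equation}\label{zeq}
\ddot z+m\dot z+L_\Sigma z=\dot\phi+\tfrac12r^2\dot z+r^2z+\mathcal R'.
\end{equation}
Now $\mathcal R'$ is linear in $(z,Dz,D^2z)$, with coefficients that vanish with the 3-jet of $w$.

Define $h=\Omega/\varpi$, where
\[
\Omega(\tau)=\int_{-\infty}^\tau\varpi\quad(\tau<0),\qquad \Omega(\tau)=-\int_\tau^\infty\varpi\quad(\tau>0).
\]
The expansions of these integrals at $r=0$ and $r=\infty$ give, for $\tau\ne0$,
\begin{equation}\label{h}
\dot h+(m-r^2/2)h=1,\qquad |h|\le\frac C{1+r^2},\qquad|\dot h|\le\frac{Cr^2}{(1+r^2)^2}.
\end{equation}
The next lemma takes the place of stability. In it, norms and inner products are those of $L^2(\Sigma)$.

\begin{lem}\label{sign}
Assume \textup{(N)}. Let $v\not\equiv0$ be a smooth solution on $\R\times\Sigma$ of
\begin{equation}\label{jac}
\ddot v+(m-r^2/2)\dot v+L_\Sigma v=0 .
\end{equation}
Suppose that $v(0)\perp K$, that $v=O(r^{-\sigma})$ as $r\to0$, and that $\int_0^\infty\varpi(\|v\|^2+\|\dot v\|^2)\dd\tau<\infty$. Put $\mathcal E=-\frac12(\langle L_\Sigma v,v\rangle+\|\dot v\|^2)$. Then
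\[
\mathcal Q(v):=A_m\mathcal E(0)+\int_{\R\setminus\{0\}}\dot h\,\varpi\|\dot v\|^2\dd\tau<0 .
\]
\end{lem}
\begin{proof}
The ODE for $v_j=\langle v,\psi_j\rangle$ has a regular singular point at $r=0$, with exponents $-m/2\pm\nu_j$. For $\nu_j^2\ge0$, its principal solution is
\[
y_j=r^{-m/2+\nu_j}\,{}_1F_1\big(\tfrac{\nu_j}2-\tfrac m4;1+\nu_j;\tfrac{r^2}4\big).
\]
The Kummer function grows like $e^{r^2/4}$ times a power of $r$, unless $\nu_j=m/2-2k$ for an integer $k\ge0$. That equation implies $k\le m/4$ and $\lambda_j=(1-2k)(m-1-2k)$. By (N), we therefore have $\int_0^\infty\varpi y_j^2=\infty$ unless $k=0$. When $k=0$, we have $\psi_j\in K$ and $y_j=1$.

If $\nu_j^2>0$, the bound at $r=0$ and \eqref{sigma} make $v_j$ a multiple of $y_j$. Hence $v_j=0$, by the bound at infinity or by $v(0)\perp K$. Only the finitely many modes with $\nu_j^2\le0$ remain. For these write $v_j=r^{-m/2}g_j$. As $\tau\to-\infty$,
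\[
g_j=\operatorname{Re}(c_je^{\nu_j\tau})+O(r^2)\quad(\nu_j^2<0),\qquad
g_j=c_j\tau+c_j'+O(r^2|\tau|)\quad(\nu_j=0),
\]
and these expansions may be differentiated. If $c_j=0$, then $v_j=0$; in the second case this is because $v_j=c_j'y_j$. Consequently
\begin{equation}\label{positive}
\lim_{\tau\to-\infty}\sum_j(\dot g_j^2-\nu_j^2g_j^2)>0 .
\end{equation}

By \eqref{jac}, $\dot{\mathcal E}=(m-r^2/2)\|\dot v\|^2$. Set $\mathcal B=\frac12\varpi\langle v,\dot v\rangle-\Omega\mathcal E$. For $\tau\neq0$,
\[
\dot{\mathcal B}=\big(\varpi-(m-r^2/2)\Omega\big)\|\dot v\|^2=\dot h\,\varpi\|\dot v\|^2,
\]
and $\mathcal B$ jumps by $A_m\mathcal E(0)$ at zero. Moreover $\mathcal B$ is integrable on $(0,\infty)$, so it tends to zero along a sequence. As $r\to0$, both $\varpi$ and $m\Omega$ equal $r^m(1+O(r^2))$. Thus
\[
\mathcal Q(v)=-\lim_{\tau\to-\infty}\frac{r^m}{2m}\big(m\langle v,\dot v\rangle+\langle L_\Sigma v,v\rangle+\|\dot v\|^2\big)
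=-\frac1{2m}\lim_{\tau\to-\infty}\sum_j(\dot g_j^2-\nu_j^2g_j^2).
\]
This is negative by \eqref{positive}.
\end{proof}

\subsection{Estimating Gaussian area and fitting the parameter}
We begin with a sharp-cutoff version of the radial identity of \cite[Section~2.3]{FH}.

\begin{lem}\label{radial}
If $N$ is the graph of a small smooth $w$ near $\partial B_1$, then
\[
F(N)=c_mA_m\int_\Sigma\frac{\mathcal L_0}{\sqrt{1+|\Pi\dot w|^2}}\Big|_{\tau=0}\dd\omega
+\int_N\dot h\,\frac{|X^\perp|^2}{r^2}\rho\dd\mu-\int_Nh\,\Phi\cdot X^\perp\rho\dd\mu .
\]
\end{lem}
\begin{proof}
By \eqref{h}, $\Div_P(hX)-\frac12r^2h=1-\dot h|X^\perp|^2/r^2$. Apply the first variation formula to $hX$ on $B_1$ and on its complement. The two boundary terms add up to $c_mA_m\int_{N\cap\partial B_1}|X^\top|$, which we evaluate by \eqref{graph}. Finally $\Phi\cdot X=\Phi\cdot X^\perp$, since $\mathbf H$ is normal almost everywhere \cite{Brakke}.
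\end{proof}

We measure the deviation from $\C_a$ by the bounded, scale-invariant function
\[
e_a(X,P)=\min_{y\in\Sigma_a}\big(|X/r-y|^2+|P-T_y\C_a|^2\big).
\]
It satisfies $|X^\perp|^2\le Cr^2e_a$ and $\sqrt{e_a}\le\sqrt{e_{a'}}+C|a-a'|$. On a $C^1$-small graph, $e_a$ is comparable to $|v|^2+|Dv|^2$, where $v=w-k(a)$.

\begin{lem}\label{tail}
There is $R_0$ such that, for all small $a$,
\[
\int_{N\setminus B_1}e_a\rho\dd\mu\le C\Big(\int_{N\cap\{1/2<r<R_0\}}e_a\dd\mu+G(N)^2+|q(a)|^2\Big).
\]
\end{lem}
\begin{proof}
Let $U$ be a smooth function of degree zero that equals $\dist(X,\C_a)^2/r^2$ in a thin conical neighborhood of $\C_a$ and is uniformly positive elsewhere. Then $U\le Ce_a$ and $r|DU|\le C\sqrt U$. Put $W=r^2U/2$.

In that neighborhood, let $P_0$ be the tangent plane of $\C_a$ at the nearest point. Then $D^2W=P_0^\perp+B$, where $B=P_0BP_0$ and $|B|\le C\sqrt U$. Since $|\mathbf H_{\C_a}|\le C|q(a)|/r$, we also have $|\tr B|\le C(|q(a)|\sqrt U+U)$. As $\tr_PP_0^\perp=\frac12|P-P_0|^2$, Young's inequality gives
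\[
\tr_PD^2W\ge ce_a-CU-C|q(a)|^2 .
\]
Outside the neighborhood this holds after increasing $C$.

Let $Z=DW-2UX$. Then $X\cdot Z=-r^2U$ and $|Z|\le Cr\sqrt U$. Moreover
$|X^\top\cdot DU|=|X^\perp\cdot DU|\le C\sqrt{e_aU}$. Therefore
\[
\Div_PZ-\tfrac12X\cdot Z\ge\tfrac c2e_a+(\tfrac12r^2-C)U-C|q(a)|^2,\qquad |X^\top\cdot Z|\le Cr^2e_a .
\]
Apply \eqref{fv} to $\zeta Z$, where $\zeta$ is a radial cutoff vanishing on $B_{1/2}$ and equal to one outside $B_1$. Use $|\Phi\cdot Z|\le\frac14r^2U+C|\Phi|^2$, and choose $R_0$ with $R_0^2/4\ge C$.
\end{proof}

For $X$ in a conical neighborhood of $\C$, define coordinates $(\omega,w)\in N\Sigma$ by $X=r\mathcal P(w)$. Let $\chi$ be a degree-zero cutoff supported there and equal to one near $\C$. Put $\mathcal L_a=\mathcal L_0(\omega,k(a),\nabla k(a))$. In the next formula, sections of $N\Sigma$ are evaluated at $\omega$ and paired pointwise.

\begin{lem}\label{fields}
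There are vector fields $Y_{a,\psi}$ on $\R^n\setminus\{0\}$, homogeneous of degree one, orthogonal to $X$, smooth in $(X,a)$ and linear in $\psi\in K$, such that for $|\psi|\le1$
\[
\Div_PY_{a,\psi}=\frac{\chi}{\mathcal L_a}\Big(q(a)\cdot Dk(a)\psi+Dq(a)\psi\cdot(w-k(a))\Big)+O\big(e_a+|q(a)|\sqrt{e_a}\big).
\]
\end{lem}
\begin{proof}
On $\Sigma_a$, let $Y$ be the normal part of $D\mathcal P(k(a))Dk(a)\psi$. Extend it to a tangent field of the sphere, prescribing the normal derivatives so that
\begin{equation}\label{killing}
\langle D_eY,e'\rangle+\langle D_{e'}Y,e\rangle=0
\end{equation}
for $e$ tangent and $e'$ normal to $\Sigma_a$ in the sphere. Then extend it with degree one. Since $X\cdot Y=0$, equation \eqref{killing} also holds for radial $e$. It says that $P\mapsto\Div_PY$ is stationary at the tangent planes of $\C_a$. Taylor expansion in $(w,P)$ thus gives
\[
\Div_PY=\chi\big(p_0(\omega)+p_1(\omega)\cdot(w-k(a))\big)+O(e_a),
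\]
where $p_0=-\mathbf H_{\Sigma_a}\cdot Y=\mathcal L_a^{-1}q(a)\cdot Dk(a)\psi$.

To find $p_1$, we use the first variation formula on the links $\mathcal P(u)$:
\[
\int_{\mathcal P(u)}\Div Y=\int_\Sigma\mathcal G(u)\cdot\xi(u).
\]
Here $\xi(u)$ is determined by requiring that $D\mathcal P(u)\xi(u)$ and $Y$ have the same normal part. It is a smooth function of $(\omega,u,\nabla u)$, and $\xi(k(a))=Dk(a)\psi$. Differentiate at $u=k(a)$ in a direction $v$. The derivatives of the area element and of $\xi$ produce first-order operators in $v$, whose coefficients are $O(|q(a)|)$ in $C^1$. The operator $D\mathcal G(k(a))$ is symmetric and maps $Dk(a)\psi$ to $Dq(a)\psi$. After an integration by parts, we get $\mathcal L_ap_1=Dq(a)\psi+O(|q(a)|)$.
\end{proof}

\begin{cor}\label{balance}
\textup{(i)} Let $V_i\to\C$ as measures, with \eqref{area} and $G(V_i)<\infty$, and let $a_i\to0$. For large $i$ there are $\hat a_i\to0$ with
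\[
|\hat a_i-a_i|\le C\int_{V_i}\sqrt{e_{a_i}}\,\rho\dd\mu,\qquad
|q(\hat a_i)|\le C\Big(G(V_i)+\int_{V_i}e_{a_i}\rho\dd\mu\Big).
\]
\textup{(ii)} The flux of a fast bubble $V$ exists, and $\langle\mathfrak f(V),\psi\rangle=\int_V\Div_PY_{0,\psi}\dd\mu$.
\end{cor}
\begin{proof}
(i) Define $\mathcal O_i(a)\in K$ by
\[
\langle\mathcal O_i(a),\psi\rangle=\int_{V_i}\chi\mathcal L_a^{-1}\,\psi\cdot(w-k(a))\,\rho\dd\mu .
\]
These maps converge in $C^1$ to the corresponding map for $\C$, which vanishes at $0$ with derivative $-c_mA_m\mathrm{Id}$. Hence $\mathcal O_i$ has a zero $\hat a_i\to0$, and $|\hat a_i-a_i|\le C|\mathcal O_i(a_i)|$. This proves the first bound. By Cauchy--Schwarz it also gives $\int e_{\hat a_i}\rho\le C\int e_{a_i}\rho$.

If $q(\hat a_i)\ne0$, apply \eqref{fv} to $Y_{\hat a_i,\psi}$ with $\psi=q(\hat a_i)/|q(\hat a_i)|$. The right side of \eqref{fv} is $O(G(V_i))$. The first term in Lemma~\ref{fields} integrates to $(c_mA_m+o(1))|q(\hat a_i)|$. The second integrates to zero, because $Dq(\hat a_i)\psi\in K$. The error is at most $C(e_{\hat a_i}+|q(\hat a_i)|^2)$. The second bound follows.

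(ii) We have $|\Div_PY_{0,\psi}|\le Ce_0$, which is integrable on $V$. The outer conormal on $\partial B_R$ is $(\mathcal P(w)+\Pi\dot w)/\sqrt{1+|\Pi\dot w|^2}$. Stationarity gives
\[
\int_{V\cap B_R}\Div_PY_{0,\psi}\dd\mu=R^m\langle\dot w(\log R),\psi\rangle+O(R^{m-2\varsigma}).
\]
Let $R\to\infty$.
\end{proof}

\section{Compactness and fast bubbles}\label{compact}
Let $(N^i_s)_{0\le s\le2}$ be rescaled integral Brakke flows satisfying \eqref{area}, with
\[
N^i_0\to\C,\qquad\delta_i^2:=F(N^i_0)-F(N^i_2)\to0 .
\]
By Lemma~\ref{transport}, $N^i_s\to\C$ uniformly in $s$. For $s_i$ in a subset of $[1/2,3/2]$ of positive measure, $V_i:=N^i_{s_i}$ is an integral varifold with $G(V_i)\le\delta_i$. Fix such times and put
\[
b_i^2=J(V_i)+\delta_i^2 .
\]
Constants in this section may depend on the sequence, but not on $i$.

\begin{prop}\label{tri}
After passing to a subsequence, one of the following holds.
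\begin{enumerate}
\item[(I)] $b_i\le C\delta_i$ and $|F(V_i)-F(\C)|\le C\delta_i^\gamma$.
\item[(II)] $b_i>0$, $\delta_i=o(b_i)$, and $|F(V_i)-F(\C)|\le C(\delta_i^\gamma+b_i^2)$. There is a fixed compact annulus $A\subset\R^n\setminus\{0\}$ with $\int_{V_i\cap A}|X^\perp|^2\dd\mu\ge cb_i^2$. If \textup{(N)} holds, then
\begin{equation}\label{onesided}
F(V_i)-F(\C)\le C\delta_i^\gamma-cb_i^2 .
\end{equation}
\item[(III)] There are $r_i\to0$ such that $r_i^{-1}V_i$ converges, with locally bounded first variation, to a fast bubble $V$, and $|F(V_i)-F(\C)|\le C(\delta_i^\gamma+r_i^{2\sigma})$. If $\Sigma$ is integrable and $\delta_i=o(r_i^m)$, then $\mathfrak f(V)=0$.
\end{enumerate}
\end{prop}

By (R), $V_i$ is the graph of some $w_i$ on annuli exhausting $\R^n\setminus\{0\}$, and $w_i\to0$ smoothly on compact sets. In particular $b_i\to0$. Put
\[
a_i=P_Kw_i(0),\qquad v_i=w_i-k(a_i),\qquad e_i=e_{a_i},
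\]
so that $v_i(0)\perp K$.

\begin{lem}\label{local}
For each compact interval $I$ and each $l$,
\[
\|\phi_i\|_{C^l(I\times\Sigma)}\le C\delta_i,\qquad\|v_i\|_{C^l(I\times\Sigma)}+|q(a_i)|\le Cb_i .
\]
Moreover
\begin{equation}\label{outer}
|F(V_i)-F(\C_{a_i})|+\int_{V_i\setminus B_1}e_i\rho\dd\mu\le Cb_i^2 .
\end{equation}
\end{lem}
\begin{proof}
Near time $s_i$, the graph function solves a strongly parabolic system that is autonomous in $s$. So $\partial_sw_i$ solves a homogeneous linear system with uniformly smooth coefficients. The normal part of $rD\mathcal P(w_i)\partial_sw_i$ is $\Phi$, whose spacetime $L^2$ norm is locally $O(\delta_i)$. Interior estimates give the bound on $\phi_i$.

By \eqref{graph}, $\dot w_i$ is $O(b_i)$ in $L^2_{\rm loc}$. Elliptic estimates for \eqref{zeq} give the same bound in $C^l_{\rm loc}$. Then \eqref{EL} shows that $\mathcal G(w_i(0))$ is $O(b_i)$ in every H\"older norm. The $K^\perp$ component of $\mathcal G(k(a_i))$ vanishes, and $L_\Sigma$ is invertible on $K^\perp$. Hence $v_i(0)=O(b_i)$, and then $q(a_i)=O(b_i)$. Integration in $\tau$ bounds $v_i$.

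Finally $\langle q(a_i),v_i(0)\rangle=0$, so $\mathcal A(w_i(0))=f(a_i)+O(b_i^2)$. Now \eqref{outer} follows from Lemmas~\ref{radial} and \ref{tail} and from \eqref{h}.
\end{proof}

Fix a small $\eta>0$. Call $r_*\in(0,1]$ \emph{good} for $N^i$ if, on
\[
|\tau-\log r_*|<2,\qquad|s-s_i|<r_*^2/4,
\]
the flow is a smooth graph whose $C^8$ norm in the variables $(\tau,\omega,(s-s_i)/r_*^2)$ is at most $\eta$. Let $\varrho_i$ be the supremum of the radii that are not good, or zero if there are none. By (R), $\varrho_i\to0$. Define $\ell_i\to0$ by
\[
\ell_i^\sigma=\varrho_i^\sigma+b_i .
\]

\begin{lem}\label{neck}
If $\eta$ is small enough, depending only on $\C$, then
\begin{equation}\label{decay}
|v_i|+|Dv_i|+|D^2v_i|\le C(\ell_i/r)^\sigma\qquad(\varrho_i<r\le1).
\end{equation}
Consequently $e_i\le C\min\{1,(\ell_i/r)^{2\sigma}\}$ on $V_i\cap B_1$.
\end{lem}
\begin{proof}
The first paragraph of the preceding proof, applied at a good scale $r$, gives
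\begin{equation}\label{forcing}
|\phi_i|+|D\phi_i|+|D^2\phi_i|\le Cr^{-m/2}\delta_i .
\end{equation}
Indeed, the squared $L^2$ norm of $\phi_i$ in the scaled variables is at most $Cr^{-m-2}\iint r^2|\Phi|^2\le Cr^{-m}\delta_i^2$.

On $e^{(-\sigma+\sqrt{-1}\xi)\tau}\psi_j$, the operator $\partial_\tau^2+m\partial_\tau+L_\Sigma$ acts as multiplication by
$(\sqrt{-1}\xi-\sigma+m/2)^2-\nu_j^2$. By \eqref{sigma}, this number has modulus at least $c(1+\xi^2+|\lambda_j|)$ for all real $\xi$, whatever the sign of $\nu_j^2$. Plancherel's theorem gives, for compactly supported $z$,
\[
\|e^{\sigma\tau}z\|_{H^2(\R\times\Sigma)}\le C\|e^{\sigma\tau}(\ddot z+m\dot z+L_\Sigma z)\|_{L^2(\R\times\Sigma)} .
\]
Choose $\eta$ and $r_0$ so small that, on $\{r\le r_0\}$, the last three terms of \eqref{zeq} can be absorbed in this estimate.

Let $\varrho_i<\varrho<e^{-2}r_0$. Apply the estimate to $\zeta\dot w_i$, where $\zeta$ is supported in $[\log\varrho,\log r_0]$ and equals one at distance at least one from the endpoints. The inner cutoff terms contribute at most $C\varrho^\sigma$. The outer ones contribute at most $Cb_i$, by Lemma~\ref{local}. The forcing contributes at most $C\delta_i$, by \eqref{forcing} and $\sigma>m/2$. Interior estimates for \eqref{zeq} now give
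\[
|\dot w_i|+|D\dot w_i|+|D^2\dot w_i|\le C(\varrho^\sigma+b_i)r^{-\sigma}
\]
away from the two endpoints. For $r$ comparable to $\varrho$ this bound follows from goodness, and for $r$ comparable to one it follows from Lemma~\ref{local}. Let $\varrho\downarrow\varrho_i$ and integrate from $\tau=0$ to obtain \eqref{decay}. The last assertion follows because $e_i$ is bounded and $\varrho_i\le\ell_i$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{tri}]
If $b_i\le C\delta_i$ along a subsequence, then Lemma~\ref{local} and \eqref{finite} give (I). So assume that $b_i>0$ and $\delta_i=o(b_i)$.

\emph{Step 1: the reduced area.}
Since $m/2<\sigma<m$, Lemma~\ref{neck}, \eqref{outer} and \eqref{area} imply
\[
\int_{V_i}e_i\rho\dd\mu\le C\ell_i^m,\qquad\int_{V_i}\sqrt{e_i}\,\rho\dd\mu\le C\ell_i^\sigma .
\]
Corollary~\ref{balance}(i) gives $|\hat a_i-a_i|\le C\ell_i^\sigma$ and $|q(\hat a_i)|\le C(\delta_i+\ell_i^m)=o(\ell_i^\sigma)$. Apply \eqref{finite} at $\hat a_i$, recalling that $\gamma m>2\sigma$. Then pass to $a_i$ by Taylor's formula, using $Dq(0)=0$. We obtain
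\begin{equation}\label{reduced}
|q(a_i)|=o(\ell_i^\sigma),\qquad|F(\C_{a_i})-F(\C)|\le C\delta_i^\gamma+o(\ell_i^{2\sigma}).
\end{equation}
Together with \eqref{outer}, this gives
\begin{equation}\label{rough}
|F(V_i)-F(\C)|\le C(\delta_i^\gamma+\ell_i^{2\sigma}).
\end{equation}
Along a subsequence, either $\varrho_i^\sigma\le Cb_i$ or $b_i=o(\varrho_i^\sigma)$.

\emph{Step 2: if $\varrho_i^\sigma\le Cb_i$, then \textup{(II)} holds.}
Here $\ell_i^\sigma$ is comparable to $b_i$. By Lemma~\ref{local}, a subsequence of $v_i/b_i$ converges smoothly on compact sets to some $v$ with $v(0)\perp K$. By \eqref{EL} and \eqref{reduced}, $v$ solves \eqref{jac}. By \eqref{decay} and \eqref{outer}, it satisfies the two growth conditions of Lemma~\ref{sign}.

Since $|X^\perp|^2\le Cr^2e_i$, the contributions to $J(V_i)$ of $B_\epsilon$ and of $\R^n\setminus B_R$ are at most
\[
Cb_i^2\epsilon^{m+2-2\sigma}\qquad\text{and}\qquad Cb_i^2R^{-2}.
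\]
The first exponent is positive by \eqref{sigma}. As $J(V_i)/b_i^2\to1$, we obtain the annulus $A$ in (II), and we see that $v\not\equiv0$.

We now expand Lemma~\ref{radial}. The integral over $\Sigma$ equals $f(a_i)+b_i^2(\mathcal E(0)+o(1))$. The last term is $O(\delta_ib_i)$. In the middle term, \eqref{h} and the two bounds just displayed allow us to pass to the limit. Thus
\[
F(V_i)-F(\C_{a_i})=c_mb_i^2\big(\mathcal Q(v)+o(1)\big).
\]
Under (N), Lemma~\ref{sign} and \eqref{reduced} give \eqref{onesided}.

\emph{Step 3: if $b_i=o(\varrho_i^\sigma)$, then \textup{(III)} holds.}
Choose a radius $r_i\in(\varrho_i/2,\varrho_i]$ that is not good. Then $\ell_i$ is comparable to $r_i$, so \eqref{rough} is the area bound in (III). Also $\delta_i^2=o(r_i^m)$. On each ball,
\[
\int_{r_i^{-1}V_i\cap B_R}|\mathbf H|^2\dd\mu\le C_R(r_i^{2-m}\delta_i^2+r_i^4)\longrightarrow0 .
\]
By Allard's compactness theorem \cite{Allard}, a subsequence of $r_i^{-1}V_i$ converges to a stationary integral varifold $V$. By \eqref{decay} and $a_i\to0$, outside $B_2$ it is a graph that decays like $r^{-\sigma}$ with two derivatives.

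Suppose that $V=\C$. Apply Lemma~\ref{transport} to $\varphi(X/r_i)$ on time intervals of length at most $r_i^2$. The right side is at most $\delta_i^2+C\delta_ir_i^{m/2}=o(r_i^m)$. Hence $r_i^{-1}N^i_{s_i+r_i^2t}\to\C$ uniformly for $|t|\le1$. These flows become ordinary Brakke flows after the dilation by $e^{-r_i^2t/2}$ and the time change $t\mapsto(1-e^{-r_i^2t})/r_i^2$. Both changes tend smoothly to the identity. By (R), $r_i$ is good for large $i$, a contradiction. So $V$ is a fast bubble.

If $\Sigma$ is integrable, then $|\Div_PY_{a_i,\psi}|\le Ce_i$ by Lemma~\ref{fields}. By Lemma~\ref{neck} and \eqref{outer},
\[
r_i^{-m}\int_{V_i\setminus B_{Rr_i}}e_i\rho\dd\mu\le C(R^{m-2\sigma}+r_i^{2\sigma-m}).
\]
Varifold convergence and Corollary~\ref{balance}(ii) therefore give
\[
c_m\langle\mathfrak f(V),\psi\rangle=\lim_ir_i^{-m}\int_{V_i}\Div_PY_{a_i,\psi}\,\rho\dd\mu .
\]
The last integral is $O(\delta_i)$ by \eqref{fv}. This proves the assertion on the flux.
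\end{proof}

\section{Uniqueness, Lojasiewicz inequality and the area gap}\label{proofs}
\subsection{The discrete inequality and continuation}
We return to the rescaled flow $N_s$. Put
\[
\beta=\sqrt{2\sigma/m}\in(1,\gamma),\qquad\theta=1-1/\beta,\qquad\delta(s)^2=E(s)-E(s+2).
\]
For $\iota\in\{0,1\}$, call a sequence $\bar s_i\to\infty$ \emph{$\iota$-bad} if $N_{\bar s_i}\to\C$ and
\begin{equation}\label{bad}
E(\bar s_i+2)>i\big(\delta(\bar s_i)+\iota\bar s_i^{-\beta}\big)^\beta .
\end{equation}
The next lemma is the usual continuation argument \cite{Simon,CM,FH}, with a summable error allowed.

\begin{lem}\label{cont}
If, for some $\iota\in\{0,1\}$, there is no $\iota$-bad sequence, then \textup{(U)} holds. If this is so for $\iota=0$, the estimates of Theorem~\ref{loja} hold as well.
\end{lem}
\begin{proof}
Recall that $E(s)=E(s+2)+\delta(s)^2$ and $\beta<2$. The hypothesis therefore gives $\epsilon_0>0$ such that
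\begin{equation}\label{disc}
E(s)^{1-\theta}\le C\big(\delta(s)+\iota s^{-\beta}\big)
\end{equation}
whenever $s$ is large and $\mathbf d(N_s,\C)\le\epsilon_0$. If $\delta(s)>\iota s^{-\beta}$, concavity gives
\[
E(s)^\theta-E(s+2)^\theta\ge\theta E(s)^{\theta-1}\delta(s)^2\ge c\delta(s).
\]
So in all cases
\begin{equation}\label{tele}
\delta(s)\le\iota s^{-\beta}+C\big(E(s)^\theta-E(s+2)^\theta\big).
\end{equation}
Suppose that $\mathbf d(N_{s_*+2j},\C)\le\epsilon_0$ for $0\le j<l$. Summing \eqref{tele} and using Lemma~\ref{transport}, we get
\begin{equation}\label{length}
\mathbf d(N_{s_*},N_s)\le C\big(s_*^{1-\beta}+E(s_*)^\theta\big)\qquad(s_*\le s\le s_*+2l).
\end{equation}
Take $s_*$ far out in a sequence along which $N_s\to\C$. By induction, \eqref{length} holds for every $l$. Letting $s_*\to\infty$ in that sequence shows that $N_s\to\C$, which is uniqueness of the tangent flow.

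Now \eqref{disc}--\eqref{length} hold at all large times. Some $s'\in[s/2,s]$ has $\delta(s')^2\le C/s$, so $E(s)\le Cs^{-\beta/2}$ by \eqref{disc}. Then \eqref{length} gives the rate in (U).

For $\iota=0$, \eqref{disc} is the first estimate of Theorem~\ref{loja}, and summing \eqref{tele} gives the second. By the first, $E^{2\theta-1}$ increases by a definite amount on each interval of length two as long as $E>0$. This gives the third.
\end{proof}

Given an $\iota$-bad sequence, we apply Proposition~\ref{tri} to $N^i_s=N_{\bar s_i+s}$. Then $\delta_i=\delta(\bar s_i)$ and $E(\bar s_i+2)\le F(V_i)-F(\C)$. Since $\gamma>\beta$ and $2\sigma=m\beta^2$, comparison with \eqref{bad} gives the following.

\begin{lem}\label{badlem}
Along an $\iota$-bad sequence, \textup{(I)} is impossible, and \textup{(II)} is impossible if \textup{(N)} holds. In case \textup{(III)} we have $\delta_i+\iota\bar s_i^{-\beta}=o(r_i^{m\beta})$. In particular $\delta_i=o(r_i^m)$, and $\bar s_ir_i^m\to\infty$ if $\iota=1$.\qed
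\end{lem}

\subsection{Proofs of the general results}
\begin{proof}[Proof of Theorem~\ref{main}, and of Theorem~\ref{loja} under \textup{(N)} and \textup{(B)}]
If (U) fails, Lemma~\ref{cont} provides a $1$-bad sequence. By Lemma~\ref{badlem} we are in case (III), with $\delta_i=o(r_i^m)$ and $\bar s_ir_i^m\to\infty$. The times $\bar s_i+s_i$ and the scales $r_i$ have the properties in Theorem~\ref{main}. Under (N) and (B), Lemma~\ref{badlem} also excludes $0$-bad sequences, and Lemma~\ref{cont} gives Theorem~\ref{loja}.
\end{proof}

A fast bubble is not a cone with vertex at the origin, so $X^\perp$ does not vanish almost everywhere on it. Hence in case (III) there is $R$ with
\begin{equation}\label{notcone}
\int_{V_i\cap B_{Rr_i}}|X^\perp|^2\dd\mu\ge cr_i^{m+2}.
\end{equation}

\begin{proof}[Proof of Theorem~\ref{uncond}\textup{(d)}]
Suppose that there is a $1$-bad sequence, and choose the slices $V_i$ at times where the hypothesis holds for all integers $R$ for which it is in force. Since $X^\perp=2(\Phi-\mathbf H)$, on each fixed ball we have
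\[
\int_{V_i\cap B_R}|X^\perp|^2\dd\mu\le C_R\big(\delta_i^2+\bar s_i^{-1-2/m}\big)
\]
for large $i$. In case (II) this gives $b_i^2\le C\bar s_i^{-1-2/m}$. As $\beta^2<1+2/m$, the area bound in (II) contradicts \eqref{bad}. In case (III) we have $\delta_i^2=o(r_i^{m+2})$, so \eqref{notcone} gives $r_i^m\le C/\bar s_i$. This contradicts Lemma~\ref{badlem}. Now apply Lemma~\ref{cont}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{gap}]
Otherwise there are shrinkers $S_i\to\C$ with $F(S_i)>F(\C)-J(S_i)/i$. Apply Proposition~\ref{tri} to the constant rescaled flows $S_i$, for which $\delta_i=0$ and $b_i^2=J(S_i)$. Cases (I) and (II) contradict this inequality, and case (III) contradicts (B).
\end{proof}

\section{Examples}\label{examples}
We show that there is no $0$-bad sequence in cases (a)--(c) of Theorem~\ref{uncond}. By Lemma~\ref{cont}, this completes the proofs of Theorems~\ref{uncond} and \ref{loja}.

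\subsection{Zero-Maslov Lagrangian flows}
Let $\mathbf i$ be the complex structure. On a zero-Maslov Lagrangian, $\mathbf H=\mathbf i\nabla\vartheta$ for a real-valued function $\vartheta$. The next lemma is a static, quantitative counterpart of the theorem of Neves \cite{Neves} that tangent flows in this class are minimal cones. The use of an isoperimetric inequality on level sets of $\vartheta$ below is also in the spirit of \cite{Neves}.

\begin{lem}\label{slab}
Let $N$ be a smooth properly immersed zero-Maslov Lagrangian with \eqref{area} and $G(N)<\infty$. For all $\vartheta_0\in\R$ and $\kappa>0$,
\[
\int_{N\cap\{|\vartheta-\vartheta_0|\le\kappa\}}|X^\perp|^2\rho\dd\mu\le C\big(G(N)^2+\kappa G(N)\big).
\]
\end{lem}
\begin{proof}
Choose a smooth $g$ with $|g|\le2\kappa$, $0\le g'\le1$, and $g'=1$ on $[\vartheta_0-\kappa,\vartheta_0+\kappa]$. Apply the first variation formula to the field $g(\vartheta)\mathbf iX$ along the immersion. All terms are integrable because $|\nabla\vartheta|\le|\Phi|+r/2$. Since $\Div_P\mathbf iX=0$ and $X\cdot\mathbf iX=0$,
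\[
\int_Ng'(\vartheta)\nabla\vartheta\cdot\mathbf iX\,\rho\dd\mu=-\int_Ng(\vartheta)\Phi\cdot\mathbf iX\,\rho\dd\mu\le C\kappa G(N).
\]
On the other hand,
$\nabla\vartheta\cdot\mathbf iX=-\mathbf H\cdot X^\perp\ge\frac14|X^\perp|^2-|\Phi|^2$.
\end{proof}

\begin{prop}
In case \textup{(a)} there is no $0$-bad sequence.
\end{prop}
\begin{proof}
By Lemma~\ref{badlem}, we must exclude (II), and (III) with $\delta_i=o(r_i^m)$.

In case (II), Lemma~\ref{local} gives $|\nabla\vartheta|=|\mathbf H|\le Cb_i$ on the graph $V_i\cap A$. So $\vartheta$ oscillates by at most $Cb_i$ on each of its finitely many components. Lemma~\ref{slab} yields
$\int_{V_i\cap A}|X^\perp|^2\le C(\delta_i^2+b_i\delta_i)=o(b_i^2)$, contrary to (II).

In case (III), put $\widetilde V_i=r_i^{-1}V_i$ and $u_i=\vartheta/r_i^2$, and take $R$ from \eqref{notcone}. For $l\in\mathbb Z$, let $m_{i,l}$ be the area of $\widetilde V_i\cap B_R\cap\{|u_i-l|\le1\}$, and let $x_{i,l}$ be the integral of $|X^\perp|^2$ over this set. Lemma~\ref{slab} with $\kappa=r_i^2$ gives
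\[
\sup_lx_{i,l}\le C\big(r_i^{-m-2}\delta_i^2+r_i^{-m}\delta_i\big)\longrightarrow0,
\]
where we used $m\ge2$. Similarly,
$\int_{\widetilde V_i\cap B_{2R}}|\nabla u_i|^2\le C(1+r_i^{-m-2}\delta_i^2)\le C$.

Apply the Michael--Simon inequality \cite{MS} to the product of a spatial cutoff and a cutoff function of $u_i-l$. It gives
\[
m_{i,l}^{(m-1)/m}\le C\int_{\widetilde V_i\cap B_{2R}\cap\{|u_i-l|\le2\}}\big(1+|\nabla u_i|+|\mathbf H|\big)\dd\mu .
\]
Thus $\sum_lm_{i,l}^{(m-1)/m}\le C$. Since $x_{i,l}\le R^2m_{i,l}$, we conclude that
\[
\int_{\widetilde V_i\cap B_R}|X^\perp|^2\dd\mu\le\sum_lx_{i,l}\le C\big(\sup_lx_{i,l}\big)^{1/m}\longrightarrow0 .
\]
This contradicts \eqref{notcone}.
\end{proof}

\subsection{Quadratic cones}
Call an integral varifold \emph{oriented} if it equals $|\mathbf T|+2V'$, where $\mathbf T$ is an integral cycle and $V'$ is an integral varifold. By White's theorem \cite[Theorem~1.2]{White}, this property is preserved under convergence with locally bounded first variation. So in cases (b) and (c), the bubble in (III) is oriented.

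For $\C_{p,q}$ we have $m=p+q+1$. The eigenvalues $\lambda_j$ are the Laplace eigenvalues of the link minus $m-1$, and the only negative one is $-(m-1)$; see \cite[Section~5.2]{FH}. The numbers in (N) are negative. Such a number equals $-(m-1)$ only if $(k-1)(m-1)=k(2k-1)$, that is, only if $k=2$ and $m=7$. This pair violates $k\le m/4$, so (N) holds.

For $m\ge7$, Fang--Han \cite[Section~5.3]{FH} prove (S3), so there is no fast bubble. By Lemma~\ref{badlem}, case (b) is reduced to the next proposition. Its proof adapts the moving plane argument that Mazet \cite{Mazet} gave for smooth hypersurfaces.

We use two results of Haslhofer--Hershkovits--White \cite[Theorem~3.1 and Corollary~3.2]{HHW}. Let $M_1,M_2$ be stationary integral $m$-varifolds in a ball of $\R^{m+1}$ about a common point $X$. Assume that their tangent cones at $X$ are smooth and have multiplicity one off an $\mathcal H^{m-1}$-null set.
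\begin{itemize}
\item \emph{Maximum principle.} The regular parts of $M_1$ and $M_2$ intersect.
\item \emph{Hopf lemma.} Suppose that the regular parts are disjoint in an open halfspace whose boundary contains $X$ and is not a tangent cone of either varifold at $X$. Then both are smooth at $X$, with distinct tangent planes.
\end{itemize}

\begin{prop}
For $3\le m\le6$, the cone $\C_{p,q}$ has no oriented fast bubble.
\end{prop}
\begin{proof}
Suppose that $V$ is one, and let $M=\spt V$.

\emph{Step 1: regularity.}
Almost every great circle meets $\Sigma$ in at most four points, and an open set of great circles misses it. By Crofton's formula, the density of $\C$ is less than two. By monotonicity, all densities of $V$ are less than two.

The iterated tangent cones of $V$ are oriented. One that is invariant along $\R^{m-1}$ consists of an even number of halfplanes, fewer than four, so it is a plane. One that is invariant along $\R^{m-2}$ then has a smooth geodesic link in $S^2$, so it is also a plane. By dimension reduction and Allard's theorem, $V$ and its tangent cones are smooth with multiplicity one off sets of dimension at most $m-3$.

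Since the singular set is $\mathcal H^{m-1}$-null, each component of $\reg M$ is stationary, hence unbounded. As $M$ has one end, $\reg M$ is connected. It remains connected after removal of a closed $\mathcal H^{m-1}$-null set. By analyticity, if $M$ agrees near one of its points with $\C$ or with a mirror image of $M$, then the two sets coincide.

Finally, $V=|\mathbf T|$, and $\mathbf T$ is the boundary of an integer-valued function that is locally constant off $M$ and jumps by $\pm1$ across $\reg M$. Its parity splits $\R^{m+1}\setminus M$ into open sets $\U,\U'$ with $\partial\U=\partial\U'=M$.

\emph{Step 2: reflection near infinity.}
Let $Q=q|x|^2-p|y|^2$. By the decay of $w$, there is a smooth $g$ on $\R^{m+1}$ with $|g|+r|Dg|=O(r^{2-\varsigma})$ such that, after relabeling, $\U=\{Q<g\}$ and $\U'=\{Q>g\}$ outside a ball. Note that $Dg\to0$ at infinity. Write $X^t$ for the reflection of $X$ in $\{x_1=t\}$. We claim that for each $t_1>0$ there is $R$ such that
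\begin{equation}\label{far}
X\in\overline\U,\quad x_1>t\ge t_1,\quad|X|\ge R\qquad\Longrightarrow\qquad X^t\in\U .
\end{equation}
Indeed, $Q(X)\le g(X)$ forces $|y|\ge c|X|$, so the segment from $X$ to $X^t$ avoids $B_{cR}$. Hence
\[
(Q-g)(X^t)\le-4qt(x_1-t)+2(x_1-t)\sup_{r\ge cR}|Dg|<0
\]
when $R$ is large.

\emph{Step 3: moving the plane.}
Let $\mathcal S$ be the set of $t>0$ such that $X^t\in\overline\U$ for all $X\in\overline\U$ with $x_1>t$. It is closed in $(0,\infty)$, and by \eqref{far} it contains all large $t$. Fix $t\in\mathcal S$.

We first show that all these points $X^t$ lie in $\U$. This is clear for $X\in\U$, since $\U$ is the interior of $\overline\U$. A failure would therefore make $M$ and $M^t$ meet in $\{x_1>t\}$. By the maximum principle above, they would have a common regular point there. At that point they touch from one side, so they agree nearby, and $M=M^t$ by Step~1. This contradicts \eqref{far}.

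Next, let $X\in M$ with $x_1=t$. Then $X$ is regular, and the outer normal of $\U$ at $X$ has nonzero first component. If $\{x_1=t\}$ is a tangent cone at $X$, this follows from Allard's theorem. Otherwise it follows from the Hopf lemma for $M$ and $M^t$. The component is positive because $t\in\mathcal S$.

Now suppose that $t_j\to t$ and $t_j\notin\mathcal S$. Choose $X_j\in\overline\U$ with first coordinate greater than $t_j$ and $X_j^{t_j}\notin\overline\U$. By \eqref{far}, a subsequence converges to some $X\in\overline\U$ with $X^t\notin\U$. By the first observation, $x_1=t$ and $X\in M$. By the second, $\overline\U$ is a subgraph in the $x_1$ direction near $X$. Then $X_j^{t_j}\in\overline\U$ for large $j$, a contradiction. So $\mathcal S$ is open, and $\mathcal S=(0,\infty)$.

\emph{Step 4: conclusion.}
Let $t\downarrow0$. The same argument applies to every direction in $\R^{p+1}$, and, with $\U'$ in place of $\U$, to every direction in $\R^{q+1}$. Thus $M$ is invariant under $O(p+1)\times O(q+1)$, and $w$ is a scalar function of $\tau$ alone. It solves an autonomous second-order ODE, whose linearization at zero has exponents $-m/2\pm\frac12\sqrt{m^2-8m+8}$. For $3\le m\le6$ both have real part $-m/2$, so no nonzero solution decays like $r^{-\varsigma}$. Hence $w=0$ near infinity, and $V=\C$ by Step~1. This is a contradiction.
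\end{proof}

\subsection{Unions of planes}
Let $\C=P_1\cup\dots\cup P_d$, where the sum of the $m$-planes $P_j$ is direct. All $\lambda_j$ are nonnegative, so (N) holds. On the $j$th component of $\Sigma$, the space $K$ consists of the restrictions of linear maps $P_j\to P_j^\perp$. These come from rotating $P_j$, so $\Sigma$ is integrable. By Lemma~\ref{badlem}, case (c) is reduced to the next proposition.

Stationary cycles asymptotic to two planes are studied in \cite{Lee,LW}, and a related fast-decay rigidity theorem for exact special Lagrangians appears in \cite{LS}. We give a direct proof of the statement needed here.

\begin{prop}
The cone $\C$ has no oriented fast bubble with zero flux.
\end{prop}
\begin{proof}
Suppose that $V=|\mathbf T|+2V'$ is one. Fix $j$, and orient $P_j$ by the corresponding end of $\mathbf T$. It suffices to show that $\mu_V\ge\mathcal H^m\llcorner P_j$. Indeed, this gives $\mu_V\ge\mu_\C$, whereas monotonicity gives $\mu_V(B_R)\le\mu_\C(B_R)$, so $V=\C$.

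\emph{Step 1: a pointwise inequality.}
Let $\pi:\R^n\to P_j$ be the orthogonal projection. Let $y:\R^n\to P_j$ be a linear map that is the identity on $P_j$ and zero on the other planes. Let $\varphi$ be the coefficient of $t^2$ in the constant $m$-form $(\pi+ty)^*\mathrm{vol}_{P_j}$. For an oriented plane $P$, put $Y=y|_P$. We claim that
\begin{equation}\label{calib}
\varphi(P)\le\tfrac{m-1}2|Y|^2 .
\end{equation}
In suitable oriented orthonormal bases, $\pi|_P$ is diagonal with entries in $[-1,1]$. The number $\varphi(P)$ is affine in each entry. So it is a convex combination of the numbers $\det\Xi\cdot\sigma_2(\Xi Y)$, where $\Xi$ ranges over the diagonal sign matrices and $2\sigma_2(B)=(\tr B)^2-\tr B^2$. Split $B$ into its scalar, tracefree symmetric and skew parts $B_1,B_2,B_3$. Then
\[
2\sigma_2(B)=(m-1)|B_1|^2-|B_2|^2+|B_3|^2,
\]
which proves \eqref{calib}. Equality holds on every plane of $\C$.

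If $m\ge3$ and $Y\ne0$, equality forces $\Xi Y$ to be scalar for each $\Xi$ of positive weight. This cannot hold for two sign matrices that differ in one entry. So all diagonal entries of $\pi|_P$ are $\pm1$, and $P=P_j$. If $m=2$, then $\varphi(P)=\det Y$, and equality means that $Y$ is zero or conformal and orientation preserving.

\emph{Step 2: equality holds almost everywhere.}
Consider
\[
I(R)=\tfrac{m-1}2\int_{V\cap B_R}|Y|^2\dd\mu-(\mathbf T\llcorner B_R)(\varphi).
\]
We have $|Y|^2=\Div_P(y^*yX)$ and $\varphi=\mathrm d(\iota_X\varphi)/m$. By stationarity and Stokes' theorem, $I(R)$ is $R^m$ times the integral over $\Sigma$ of a smooth function of $(\omega,w,Dw)$. This integral vanishes at $w=0$, and its linear part is
\[
\tfrac{m-1}2\int_\Sigma y^*y\,\omega\cdot(2w+\dot w)-\int_\Sigma\iota_w\varphi .
\]
On each component of $\Sigma$, the coefficients of $w$ and $\dot w$ are linear in $\omega$. So only $P_Kw$ and $P_K\dot w$ contribute, and these are $o(R^{-m})$ because the flux is zero. The remainder is $O(R^{-2\varsigma})$. Hence $I(R)\to0$. It follows that $Y=0$ almost everywhere on $V'$, and that equality holds in \eqref{calib} almost everywhere on $\mathbf T$.

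\emph{Step 3: the case $m\ge3$.}
Almost everywhere, either $Y=0$ or $P=P_j$. Let $\mu_j$ be the restriction of $\mu_V$ to $\{P=P_j\}$. Testing stationarity with $\zeta\,y^*e$, for $e\in P_j$ and $\zeta\in C^\infty_c$, gives $\int\partial_e\zeta\dd\mu_j=0$. So $\mu_j$ is invariant under translations along $P_j$. On the $j$th end we have $Y\neq0$, so that end is parallel to $P_j$. It lies in $P_j$ because $r|w|\to0$. Thus $\mu_j\ge\mathcal H^m\llcorner P_j$.

\emph{Step 4: the case $m=2$.}
On the ends, $\ddot w+2\dot w+L_\Sigma w=O(r^{-2\varsigma})$. The homogeneous solutions decaying faster than $r^{-1}$ have rates $r^{-2},r^{-3},\dots$, and those of rate $r^{-2}$ take values in $K$. Since the flux is zero and $\varsigma>1$, separation of variables gives $w=o(r^{-2})$. So $|X||y(X)|\to0$ on all ends except the $j$th. In particular, $y|_{\spt V}$ is proper over $P_j\setminus\{0\}$.

By the constancy theorem, $y_\#\mathbf T$ has constant multiplicity on $P_j\setminus\{0\}$, and the $j$th end shows that it is one. Since $\det Y=\frac12|Y|^2\ge0$, there is no cancellation. By the area formula, almost every $\xi\in P_j$ has exactly one preimage $X(\xi)$ in the rectifiable set carrying $V$, and $\frac12|Y|^2\mu_V$ is the image of Lebesgue measure under $\xi\mapsto X(\xi)$.

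Let $L$ be a linear function and $\zeta\in C^\infty_c(P_j\setminus\{0\})$. Test stationarity with $L\,D(\zeta\circ y)-(\zeta\circ y)DL$. By conformality of $Y$,
\[
0=\int_VL\,\tfrac12|Y|^2(\Delta\zeta)\circ y\dd\mu=\int_{P_j}L(X(\xi))\Delta\zeta\dd\xi .
\]
So $X(\xi)-\xi$ is harmonic on $P_j\setminus\{0\}$. It is $o(|\xi|^{-1})$ at zero and tends to zero at infinity, so it vanishes. Therefore $\mu_V\ge\mathcal H^2\llcorner P_j$.
\end{proof}

\end{document}
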